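\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\sph}{\mathbb S}
\newcommand{\II}{\mathrm{II}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Llarull's theorem for essential maps]{Trace norm rigidity and Llarull's theorem for essential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Llarull's rigidity theorem for all maps $M^n\to\sph^n$ and
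$M^n\to\sph^{n-1}$, $n\geq3$, that are not null-homotopic, with no spin or
orientability assumption and under the weakest convex bound on the
differential. The sphere may be replaced by any closed manifold of sectional
curvature at most one, or multiplied by any closed aspherical manifold.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to weaken both the topological and the metric
hypothesis of Llarull's theorem for nonspin manifolds. Llarull \cite{Llarull}
showed that a $1$-Lipschitz map $F\colon M^n\to\sph^n$ of nonzero degree from a
closed spin manifold with $\Sc\geq n(n-1)$ is an isometry. Listing
\cite{Listing} gave a scale-invariant form of the hypothesis. Recently
Wang--Wang--Xie--Zhu \cite[Theorems 1.1 and 1.2]{WWXZ} removed the spin
assumption: a map of nonzero degree with $\Sc\geq n(n-1)\|dF\|^2$ is a
homothety.

We replace the degree by the homotopy class, and the operator norm by the
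trace norm $\|dF\|_{\tr}$, which is the sum of the singular values of $dF$. The
domain may also have one more dimension than the sphere. Throughout, manifolds
are connected and $\sph^k$ is the unit sphere.

\begin{theorem}\label{thm:sphere}
Let $(M^n,g)$ be a closed Riemannian manifold, orientable or not, with
$n\geq3$. Let $k\in\{n-1,n\}$, and let $F\colon M\to\sph^k$ be a smooth map
that is not null-homotopic. Assume that
\begin{equation}\label{eq:hyp}
\Sc(g)\geq\frac{k-1}{k}\,\|dF\|_{\tr}^2 .
\end{equation}
Then, after a constant rescaling of $g$,
\begin{itemize}
\item if $k=n$, the map $F$ is an isometry;
\item if $k=n-1$, the universal cover of $M$ is $\sph^{n-1}\times\R$ and $F$
lifts to the projection.
\end{itemize}
\end{theorem}

Since $\|dF\|_{\tr}\leq k\|dF\|$, this contains the two theorems of
\cite{WWXZ} just mentioned for $n\geq3$. It fails for $k=n-2$, as one sees by
projecting the product of $\sph^k$ with a two-sphere onto $\sph^k$.

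Theorem~\ref{thm:sphere} is a special case of a result for targets of any
dimension. We call $F\colon M^n\to Z$ \emph{essential} if it is not homotopic
to a map into the $(n-2)$-skeleton of $Z$. For example, $F$ is essential if it
induces a nonzero map on $H_n$ or $H_{n-1}$ with some coefficients.

\begin{theorem}\label{thm:target}
Let $(M^n,g)$ and $(Z,g_Z)$ be closed Riemannian manifolds, where $n\geq3$ and
$Z$ has sectional curvature at most $1$. Put $k=\min\{n,\dim Z\}$. Let
$F\colon M\to Z$ be a smooth essential map satisfying \eqref{eq:hyp}. Then,
after a constant rescaling of $g$, the universal cover of $M$ is
$\sph^k\times\R^{n-k}$, and $F$ lifts to the projection onto $\sph^k$ followed
by a totally geodesic isometric immersion $\sph^k\to Z$.
\end{theorem}

The same argument allows any codimension when the remaining directions are
aspherical.

\begin{theorem}\label{thm:aspherical}
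Let $2\leq k<n$. Let $(M^n,g)$ and $N^{n-k}$ be closed and oriented, with $N$
aspherical. Let $(F,\Phi)\colon M\to\sph^k\times N$ be a smooth map of nonzero
degree such that $F$ satisfies \eqref{eq:hyp}. Then, after a constant
rescaling of $g$, the universal cover of $M$ is $\sph^k\times\R^{n-k}$ and $F$
lifts to the projection.
\end{theorem}

Most earlier extensions of Llarull's theorem use the Dirac operator, and so
concern spin maps. Goette--Semmelmann \cite{GS} treated targets with
nonnegative curvature operator and nonzero Euler characteristic.
Cecchini--Lockman--Tony--Zeidler \cite{CLTZ} treated all compact symmetric
spaces, and Riedler--Tony \cite{RT} allowed an enlargeable factor. Without
spin, dimension four is due to Cecchini--Wang--Xie--Zhu \cite{CWXZ}, and the
general case \cite{WWXZ} is proved by descent along capillary hypersurfaces.
G.~Zhu \cite{Zhu} deduced from it the case of Theorem~\ref{thm:aspherical} in
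which $N$ is a torus, $F$ is $1$-Lipschitz and $\Sc\geq k(k-1)$. The trace norm
already occurs in the boundary comparison \cite[Theorem 2.1]{WWXZ}, and the
half-cylinder argument given there can be used to exclude strict inequality in
\eqref{eq:hyp} for maps of nonzero degree to $\sph^n$. That descent follows
the latitudes of the sphere and keeps track of an integer degree, and neither
is available in Theorem~\ref{thm:target}.

We do not lower the dimension. Instead we enlarge the metric and deform the
map until its Lipschitz constant is arbitrarily small, at a cost in scalar
curvature of no more than the right side of \eqref{eq:hyp}, up to an
arbitrarily small error (Theorem~\ref{thm:contraction}). This turns a
non-sharp obstruction into a sharp one. The obstruction we use is the spectral
Urysohn width theorem of the preprints \cite{OAIwidth,OAIthree}, quoted as
Theorem~\ref{thm:width}.

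The deformation is assembled from graphs of prescribed mean curvature. Their
scalar curvature identity goes back to Schoen--Yau \cite{SY}. The idea of
iterating such graphs to shorten the coordinates of a map appears in
\cite{OAIiness}, with a non-sharp loss. To obtain the sharp constant, we make
the iteration imitate the harmonic map heat flow \cite{ES} and control it by
Perelman's functional \cite{Perelman} with a convex function of $dF$
subtracted. For the energy density, this is the functional of \cite{Muller}.

\begin{remark}\label{rem:area}
Condition \eqref{eq:hyp} is the weakest convex hypothesis of its kind. Let $V$
be a convex function of $n\times n$ matrices that depends only on the singular
values. Round spheres show that $\Sc>V(dF)$ can exclude maps of degree one only
if $V(sI)\geq n(n-1)s^2$ for all $s>0$. Averaging over permutations of the
singular values then gives $V(p)\geq\frac{n-1}{n}\|p\|_{\tr}^2$.

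In particular, \eqref{eq:hyp} holds if $\Sc\geq k(k-1)$ and $F$ is
area-nonincreasing and $(k-1)$-Lipschitz, because $\ell+(k-1)/\ell\leq k$ for
$1\leq\ell\leq k-1$. Area dilation itself is not convex. We do not settle the
question, recorded in \cite{WWXZ}, whether the Lipschitz bound can be dropped
here.
\end{remark}

Section~\ref{sec:reduction} derives the three theorems from the contraction
theorem. Section~\ref{sec:weighted} introduces a smoothed trace norm and proves
the facts about weighted scalar curvature that we need.
Section~\ref{sec:deformation} constructs the deformation.

\section{Reduction to a contraction theorem}\label{sec:reduction}

For a continuous function $V$ on a closed manifold $(M,g)$, let $\lambda(g,V)$
be the lowest eigenvalue of $-4\Delta_g+\Sc(g)-V$. Put $c_k=(k-1)/k$ and
$V_*(p)=c_k\|p\|_{\tr}^2$. The following theorem has no topological
hypothesis.

\begin{theorem}\label{thm:contraction}
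Let $(M^n,g)$ and $Z$ be closed, let $Z$ have sectional curvature at most $1$,
and let $k=\min\{n,\dim Z\}\geq2$. For every smooth $F\colon M\to Z$ and every
$\varepsilon>0$, there are a metric $g'\geq g$ and a smooth
$\varepsilon$-Lipschitz map $F'\colon(M,g')\to Z$ homotopic to $F$ such that
\[
\lambda(g',0)\geq\lambda\bigl(g,V_*(dF)\bigr)-\varepsilon .
\]
\end{theorem}

By Nash's theorem we regard $Z$ as a submanifold of some $\R^q$. Let $\pi$ be
the nearest point projection and $\II$ the second fundamental form. In an
orthonormal frame of $M$, the differential $dF$ is a $q\times n$ matrix. We call
such a matrix $p$ \emph{tangent} if its columns $p_i$ lie in one tangent space
of $Z$. For $J$ tangent at the same point, put
\begin{equation}\label{eq:gauss}
\mathcal R_p(J)=\sum_{i,j}\la R^Z(p_i,p_j)p_j,J_i\ra
=\sum_{i,j}\Bigl(\la\II(p_i,J_i),\II(p_j,p_j)\ra-\la\II(p_j,J_i),\II(p_i,p_j)\ra\Bigr).
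\end{equation}
The symbol $|\cdot|$ denotes the Hilbert--Schmidt norm.

\subsection{From contraction to the sharp inequality}

\begin{theorem}[\cite{OAIthree} for $n=3$, \cite{OAIwidth} for $n\geq4$]\label{thm:width}
For $n\geq3$ there is a constant $D_n$ with the following property. If a
complete Riemannian $n$-manifold without boundary satisfies
$-4\Delta+\Sc\geq\lambda>0$ in the sense of quadratic forms, then it has a
continuous map to a simplicial complex of dimension at most $n-2$ whose fibers
have diameter at most $D_n/\sqrt\lambda$.
\end{theorem}

\begin{lemma}\label{lem:inequality}
Under the topological hypotheses of Theorem~\ref{thm:target} or
Theorem~\ref{thm:aspherical}, we have $\lambda(g,V_*(dF))\leq0$ for every
metric $g$ on $M$.
\end{lemma}

\begin{proof}
Suppose that $\lambda_0=\lambda(g,V_*(dF))>0$, and put
$D=1+D_n\sqrt{2/\lambda_0}$. Let $(g',F')$ be given by
Theorem~\ref{thm:contraction} for a small $\varepsilon<\lambda_0/2$. The first
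eigenfunction lifts to a positive solution on each covering $\widehat M$ of
$(M,g')$. Hence $-4\Delta+\Sc\geq\lambda_0/2$ on $\widehat M$.

Let $\Omega\subset\widehat M$ be a compact domain. By
Theorem~\ref{thm:width} and compactness, $\Omega$ has a finite open cover
$\{O_i\}$ by sets of diameter less than $D$ whose nerve $\mathsf P$ has
dimension at most $n-2$. Choose $x_i\in O_i$, and let
$\rho\colon\Omega\to\mathsf P$ be given by a partition of unity. Extend
$i\mapsto F'(x_i)$ affinely over $\mathsf P$ and compose with $\pi$. If
$\varepsilon D$ is small in terms of $Z$, this defines
$\psi\colon\mathsf P\to Z$ with $\psi\circ\rho$ homotopic to $F'|_\Omega$.
Taking $\Omega=\widehat M=M$, we see that $F$ is not essential.

In the setting of Theorem~\ref{thm:aspherical}, replace $N$ by a finite cover
so that $\Phi$ is surjective on $\pi_1$. Let
$\widehat\Phi\colon\widehat M\to\widetilde N$ be the proper map obtained by
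pulling back the universal cover. Since $\widetilde N$ is uniformly
contractible, $i\mapsto\widehat\Phi(x_i)$ extends to a map
$\psi'\colon\mathsf P\to\widetilde N$ with $\psi'\circ\rho$ homotopic to
$\widehat\Phi|_\Omega$. Moreover, the images of the simplices and the tracks of
the homotopy have diameter at most some $D'$ independent of $\Omega$.

Fix $y\in\widetilde N$ and choose $\Omega$ so that its interior contains
$\widehat\Phi^{-1}(\overline B_{3D'}(y))$. Let $\mathsf P_0$ be the smallest
subcomplex containing $\rho(\partial\Omega)$. The degree of $(F,\Phi)$ is
computed by the homomorphism
\[
H_n(\Omega,\partial\Omega)\longrightarrow
H_n\bigl(\sph^k\times\widetilde N,\ \sph^k\times(\widetilde N\setminus\{y\})\bigr).
\]
It factors through $H_n(\mathsf P,\mathsf P_0)=0$, a contradiction.
\end{proof}

\subsection{The equality case}

\begin{lemma}\label{lem:equality}
Let $Z$ and $k$ be as in Theorem~\ref{thm:contraction}, and let $F$ be
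nonconstant and satisfy \eqref{eq:hyp}. Suppose that
$\lambda(g',V_*(dF'))\leq0$ for all metrics $g'$ and all $F'$ homotopic to $F$.
Then, after a constant rescaling of $g$, the following hold: $\nabla dF=0$,
the map $dF$ has rank $k$ with nonzero singular values equal to $1$,
$\Ric(g)=(k-1)F^*g_Z$, and all planes in the image of $dF$ have curvature $1$.
\end{lemma}

\begin{proof}
The hypotheses force $\Sc(g)=V_*(dF)$. Along a smooth deformation $(g_s,F_s)$,
the function $\Sc(g_s)-V_*(dF_s)$ is uniformly $O(s)$. By the spectral gap of
the Laplacian, the lowest eigenvalue equals the mean of this function up to
$O(s^2)$. Thus the right derivatives at $s=0$ satisfy
\begin{equation}\label{eq:firstvar}
\int_M\partial_s^+\bigl(\Sc(g_s)-V_*(dF_s)\bigr)\,dv_g\leq0 .
\end{equation}

At a point, choose a frame in which $p=dF$ has orthogonal columns, of lengths
$\ell_1,\dots,\ell_k,0,\dots,0$. Put $T=c_k\|p\|_{\tr}(p^Tp)^{1/2}$. Every
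subgradient $\Xi$ of $V_*$ at $p$ satisfies $p^T\Xi=2T$, and
$\Xi_i=2c_k\|p\|_{\tr}\,p_i/\ell_i$ whenever $\ell_i>0$. A directional
derivative of $V_*$ is the maximum of the pairings with its subgradients. So
varying only $g$ in \eqref{eq:firstvar} gives $\Ric(g)=T$.

Next vary $F$ in the direction of its tension field $\tau$. The Weitzenb\"ock
formula reads
\[
\nabla\tau=\Delta dF-dF\circ\Ric+\sum_jR^Z(dF(\cdot),p_j)p_j .
\]
The function $V_*(dF)=\Sc(g)$ is smooth. In radially parallel frames at the
given point it is touched from below by $V_*(p)+\la\Xi,dF-p\ra$, so
$\la\Xi,\Delta dF\ra\leq\Delta\Sc(g)$. Therefore
$\la\Xi,\nabla\tau\ra\leq\Delta\Sc(g)+\mathcal R_p(\Xi)-2|T|^2$, and
\[
\mathcal R_p(\Xi)-2|T|^2\leq
2c_k\|p\|_{\tr}\Bigl(\frac1k\sum_i\ell_i\sum_j\ell_j^2-\sum_i\ell_i^3\Bigr)\leq0
\]
by the curvature bound and Chebyshev's inequality. The left side does not
depend on $\Xi$ and is continuous on $M$, so it vanishes by
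\eqref{eq:firstvar}. Hence $\ell_1=\dots=\ell_k$ everywhere, and the planes in
the image of $dF$ have curvature $1$.

It follows that $\Ric(g)=(k-1)F^*g_Z$ and $V_*(dF)=(k-1)|dF|^2$. Since
$V_*(dF')\leq(k-1)|dF'|^2$ for every $F'$, inequality \eqref{eq:firstvar} shows
that $F$ is harmonic. Pairing the Weitzenb\"ock formula with $dF$ and
integrating now gives $\nabla dF=0$. So $\ell_1$ is a positive constant.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sphere}, \ref{thm:target} and \ref{thm:aspherical}]
A map to $\sph^{n-1}$ or $\sph^n$ is essential exactly when it is not
null-homotopic, and an essential map has $k\geq n-1\geq2$. So
Lemmas~\ref{lem:inequality} and \ref{lem:equality} apply in all cases. By the
de Rham theorem, the universal cover of $M$ is $\sph^k\times M_0$, where $M_0$
is tangent to $\ker dF$, and $F$ has the stated form. If $k\geq n-1$, then
$M_0=\R^{n-k}$.

In Theorem~\ref{thm:aspherical}, the Cheeger--Gromoll theorem \cite{CG} shows
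that $M_0$ splits off a factor $\R^j$ and that $\pi_1(M)$ is virtually
$\mathbb Z^j$. The image of $\pi_1(M)$ has finite index in $\pi_1(N)$. As $N$
is closed and aspherical, $j\geq n-k$. Hence $M_0=\R^{n-k}$.
\end{proof}

\section{Convex energy and weighted scalar curvature}\label{sec:weighted}

We first smooth $V_*$. Fix $\delta\in(0,1)$. For a $q\times n$ matrix $p$, put
\[
z=\delta(1+|p|^2)^{1/2},\qquad w=\tr\,(p^Tp+z^2)^{1/2},\qquad W(p)=c_kw^2 .
\]
Then $W\to V_*$ locally uniformly as $\delta\to0$. From now on, $C$ denotes
constants depending only on $n$, $\delta$ and $Z\subset\R^q$.

\begin{lemma}\label{lem:W}
The function $W$ is smooth and convex, and has the following properties.
\begin{enumerate}
\item $\nabla W(p)=2A(p)p$, where $A(p)$ is a nonnegative symmetric matrix
depending only on $pp^T$, and $|A|+(1+|p|)|DA|\leq C$. As a function of the
eigenvalues of $p^Tp$, $W$ has partial derivatives in $[0,C]$.
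\item If $p$ is tangent at $y$, then so is $J=A(p)p$, and
$D^2W(p)\,\II(\xi,p)=2\,\II(\xi,J)$ for $\xi\in T_yZ$.
\item For such $p$, we have $\mathcal R_p(J)\leq|p^TJ|^2$ and
$\mathcal R_p(p)\leq\la p^Tp,p^TJ\ra$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $w$ is the trace norm of the matrix obtained by stacking $p$ and
$zI$. This norm is convex in $(p,z)$ and increasing in $z\geq0$, and $z$ is
convex in $p$. So $W$ is convex. Differentiation gives $\nabla W=2p\mu$, where
\[
\mu=c_kw\Bigl((p^Tp+z^2)^{-1/2}+\delta^2\tr\,(p^Tp+z^2)^{-1/2}\,I\Bigr).
\]
We obtain $A$ by replacing the first $p^Tp$ with $pp^T$. Both $A$ and $\mu$ are
restrictions to $x=1$ of smooth functions of $(x,p)\neq0$ that are homogeneous
of degree zero. This proves (1).

If $\zeta$ has normal columns, then $p^Tp$ is stationary in the direction
$\zeta$. Thus $D^2W(p)\zeta=2\zeta\mu$, and (2) follows since $J=p\mu$.

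For (3), assume that the columns of $p$ are orthogonal, with squared lengths
$x_1\geq\dots\geq x_k\geq0$ and all others zero. Then $J_i=\mu_ip_i$, and the
formula for $\mu$ gives $\sum_i\mu_i^{-1}\leq c_k^{-1}$. It also shows that
$T_i=\mu_ix_i$ and $\mu_iT_i$ are nonincreasing in $i$. We apply Chebyshev's
inequality twice, the second time to $T_i$ and $\mu_iT_i$ with weights
$\mu_i^{-1}$:
\[
\mathcal R_p(J)\leq\sum_{i\neq j}T_ix_j\leq c_k\sum_iT_i\sum_jx_j\leq\sum_iT_i^2 .
\]
Similarly,
$\mathcal R_p(p)\leq\sum_{i\neq j}x_ix_j\leq c_k(\sum_ix_i)^2\leq\sum_i\mu_ix_i^2$
by the Cauchy--Schwarz inequality.
\end{proof}

Let $m=e^{-f}dv_g$ be a smooth positive measure on $M$. We write $\dv$ for the
divergence with respect to $m$; on vector fields it does not depend on the
metric. The weighted scalar curvature is
\[
S(g)=\Sc(g)+2\Delta f-|\nabla f|^2 .
\]
\emph{When the metric changes, $m$ is kept fixed.} Substituting
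$e^{-f/2}\varphi$ in the Rayleigh quotient gives
\begin{equation}\label{eq:rayleigh}
\lambda(g,V)=\inf\Bigl\{\int_M\bigl(4|d\varphi|_g^2+(S(g)-V)\varphi^2\bigr)\,dm:\ \int_M\varphi^2dm=1\Bigr\}.
\end{equation}
With $\Ric_m=\Ric+\nabla^2f$, commuting derivatives gives
\begin{equation}\label{eq:bochner}
\dv\nabla_XY=\tr(\nabla X\circ\nabla Y)+X(\dv Y)+\Ric_m(X,Y).
\end{equation}
It is important that no curvature of $g$ appears in the next formula, other
than $S(g)$.

\begin{lemma}\label{lem:variation}
Let $g'$ be a metric with inverse $G=g^{-1}-t\sum_aX_a\otimes Y_a$, and let
$\Gamma=\nabla'-\nabla$. Then
\[
S(g')=S(g)+t\sum_a\Bigl(\tr(\nabla X_a\circ\nabla Y_a)+X_a(\dv Y_a)+\dv\bigl((\dv X_a)Y_a\bigr)\Bigr)
+G^{ij}\Gamma^h_{il}\Gamma^l_{jh}.
\]
\end{lemma}

\begin{proof}
Write $m=e^{-f'}dv_{g'}$, so that $\Gamma^h_{hj}=\partial_j(f'-f)$. The formula
for the difference of two Ricci tensors becomes
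\[
(\Ric'_m)_{ij}=(\Ric_m)_{ij}+e^f\nabla_h(e^{-f}\Gamma^h_{ij})-\Gamma^h_{il}\Gamma^l_{jh}.
\]
From $\nabla_hG^{ij}=-\Gamma^i_{hl}G^{lj}-\Gamma^j_{hl}G^{il}$ we get
$\dv G=-G^{ij}\Gamma_{ij}-G\,df'$. Inserting these in
$S(g')=\la G,\Ric'_m\ra+\dv(G\,df')$ yields
\[
S(g')=\la G,\Ric_m\ra-\dv\dv G+G^{ij}\Gamma^h_{il}\Gamma^l_{jh}.
\]
Subtract the same identity for $g$, and use
$\dv(X\otimes Y)=(\dv X)Y+\nabla_XY$ and \eqref{eq:bochner}.
\end{proof}

\begin{lemma}\label{lem:graph}
Let $t,\kappa,\sigma>0$, and put $\phi(s)=\kappa\sigma\tan(s/\sigma)$ for
$|s|<\pi\sigma/2$. For every $u_0\in C^\infty(M)$ there is $u\in C^\infty(M)$
with $|u-u_0|<\pi\sigma/2$ such that $Y=\nabla u/\sqrt{1+t|du|^2}$ satisfies
\[
\dv Y=\nu:=\phi(u-u_0).
\]
The metric $\tilde g=g+t\,du^2$ has inverse $g^{-1}-tY\otimes Y$, and
\begin{equation}\label{eq:SY}
S(\tilde g)\geq S(g)+t\bigl(\nu^2+2Y(\nu)\bigr).
\end{equation}
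\end{lemma}

\begin{proof}
Put $\omega=\sqrt{1+t|du|^2}$. Then
$\nabla Y=\omega^{-1}\tilde g^{-1}\nabla^2u$ and
$\Gamma^h_{ij}=t\omega^{-2}\nabla^hu\,\nabla_i\nabla_ju$. Hence
$\tr(\nabla Y\circ\nabla Y)$ and $\tilde g^{ij}\Gamma^h_{il}\Gamma^l_{jh}$ are
nonnegative, and Lemma~\ref{lem:variation} gives \eqref{eq:SY}.

For existence, use the continuity method with data $su_0$, $0\leq s\leq1$,
starting from $u=0$. The linearization is invertible since $\phi'\geq\kappa$.
At the extrema of $u-su_0$, the maximum principle bounds $\nu$ in terms of the
data. So $u-su_0$ stays in a fixed compact subinterval of the domain of $\phi$.
At a maximum of $|du|^2$, the field
$\nabla_YY=\frac12\omega^{-2}\tilde g^{-1}d|du|^2$ has nonpositive divergence.
There \eqref{eq:bochner} gives
\[
\phi'\,\omega^{-1}\la du,du-s\,du_0\ra=Y(\nu)\leq t^{-1}\sup|\Ric_m| ,
\]
which bounds $|du|$. The H\"older gradient estimate and the Schauder estimates
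\cite[Chapters 6 and 13]{GT} complete the argument.
\end{proof}

\section{Graph deformation and proof of the contraction theorem}\label{sec:deformation}

The proof of Theorem~\ref{thm:contraction} repeats one step of small length
$t$, which goes as follows.
\begin{enumerate}
\item We smooth the coordinates of $F$ one at a time by Lemma~\ref{lem:graph},
obtaining $U\colon M\to\R^q$. We move $F$ towards $U$ and enlarge $g$ in the
directions of $dU$.
\item Where $dU$ is large, \eqref{eq:SY} gives a large gain in scalar
curvature.
\item Elsewhere we expand in $t$. Up to a divergence, the loss is the curvature
term $\mathcal R$, and Lemma~\ref{lem:W} shows that the decrease of the energy
pays for it.
\end{enumerate}
The admissible step length will not depend on the geometry of $M$.

Let $L=0$ or $L\geq1$. Given $K\geq1$ and $\gamma\in(0,1)$, a \emph{profile of
width $L$} is a smooth nondecreasing function
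$\varrho\colon[0,\infty)\to[\delta/K,1]$ with $(1+x)\varrho'(x)\leq\gamma$ and
$\varrho=1$ on $[L^2,\infty)$. Its energy is
\[
V_\varrho(p)=W(p)+K\int_0^{|p|^2}\varrho(x)\,dx .
\]

\begin{proposition}\label{prop:step}
There are $K$ and $\gamma$, depending only on $n$, $\delta$ and
$Z\subset\R^q$, with the following property. Given $L$ and $\epsilon>0$, there
is $b_0\geq0$, equal to $0$ if $L=0$, and for each compact interval
$I\subset(b_0,\infty)$ there is $t_0>0$, such that the following holds.

Let $b\in I$, let $0<t\leq t_0$, and let $\varrho$ be a profile of width $L$.
Let $(M^n,g)$ be closed, and let $F\colon M\to Z$ be smooth with
$F^*g_Z\leq bg$. Then there are a metric $g'\geq g$ and a smooth map $F'$
homotopic to $F$ such that
\begin{gather}
F'^*g_Z\leq(1-tb/4)\,b\,g',\label{eq:lip}\\
\lambda\bigl(g',V_\varrho(dF')+t\gamma|dF'|^4\bigr)\geq\lambda\bigl(g,V_\varrho(dF)\bigr)-t\epsilon ,\label{eq:step}
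\end{gather}
where $dF'$ is measured in the metric $g'$.
\end{proposition}

In the proof we choose in turn a small $\sigma$, a large $K$ and a small
$\gamma$, all in terms of the constants $C$. Constants written $C_L$ may also
depend on $\sigma$, $K$ and $L$. Constants implicit in $O(\cdot)$ may depend on
$I$ as well. None of them depends on $(M,g,F)$ or on the particular profile. We
assume $b_0\geq4L^2$, and put
\[
\kappa=Kb,\qquad\Lambda=60q(q+n^2).
\]

\subsection{Construction of the metric and the map}
Put $V=V_\varrho(dF)$ and $\lambda=\lambda(g,V)$. Let $m$ be $dv_g$ times the
square of the first eigenfunction, so that $S(g)-V=\lambda$.

Let $F^1,\dots,F^q$ be the coordinates of $F$, and put $g_0=g$. For
$a=1,\dots,q$, apply Lemma~\ref{lem:graph} to $g_{a-1}$ and $u_0=F^a$. This
gives a function $U^a$, a vector field $Y_a$ and the metric
$g_a=g_{a-1}+t(dU^a)^2$. Put
\[
v=U-F,\qquad\eta=dv,\qquad\nu_a=\dv Y_a=\phi(v^a).
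\]
Then $|v|\leq C\sigma$, $\kappa|v|\leq|\nu|$, and
\begin{equation}\label{eq:phi}
\phi'(v^a)=\kappa+\frac{\nu_a^2}{\kappa\sigma^2},\qquad
|\nu-\kappa v|\leq\frac{|\nu|^2}{\kappa\sigma}.
\end{equation}

Unless indicated otherwise, norms and derivatives refer to $g$. Fix a smooth
function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to
$0$ on $[1,\infty)$. Put $\chi(p)=\chi_0(|p|^2/\Lambda b)$,
$r=\varrho(|dU|^2)$ and $r_0=\varrho(|dF|^2)$. Define
\begin{gather*}
X_a=rY_a+\frac2K\,\chi(dU)\sum_{a'}A_{aa'}(dU)\,Y_{a'},\\
g'^{-1}=g^{-1}-t\sum_aX_a\otimes Y_a,\qquad F'=\pi(F+tb\,v).
\end{gather*}
Where $|dU|^2\geq\Lambda b$ we have $g'=g_q$, and elsewhere $g'=g+O(t)$. So for
small $t$, $g'$ is a metric and $F'$ is homotopic to $F$. Since $A\geq0$, we
have $g'^{-1}\leq(1-r)g^{-1}+rg_q^{-1}$. As $r<1$ only where $|dU|\leq L$, it
follows that
\[
g\leq g',\qquad g_q\leq(1+tL^2)g' .
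\]

At $F+tbv$ we have $\|d\pi\|\leq1+C\sigma tb$, and
$d(F+tbv)=(1-tb)dF+tb\,dU$. Using
$2\la y,u\ra\leq\frac54|y|^2+\frac45|u|^2$, we obtain for small $\sigma$ and
$t$
\begin{equation}\label{eq:pullback}
F'^*g_Z\leq\Bigl(1-\frac{tb}2\Bigr)F^*g_Z+\frac9{10}\,tb\sum_a(dU^a)^2
\leq\Bigl(1-\frac{tb}2\Bigr)b\,g_q .
\end{equation}
Since $b\geq4L^2$, this proves \eqref{eq:lip}.

Put $V'=V_\varrho(dF')$. We shall find a smooth vector field $\mathcal Y$,
vanishing where $|dU|^2>\Lambda b$, such that
\begin{equation}\label{eq:pointwise}
S(g')-V'-t\gamma|dF'|_{g'}^4\geq\lambda-t\epsilon+t\dv\mathcal Y+\frac{t^2}4|\mathcal Y|_{g'}^2 .
\end{equation}
By \eqref{eq:rayleigh} this implies \eqref{eq:step}, because
\[
\int_M\Bigl(4|d\varphi|_{g'}^2+\bigl(t\dv\mathcal Y+\tfrac{t^2}4|\mathcal Y|_{g'}^2\bigr)\varphi^2\Bigr)dm
=\int_M\bigl|2\nabla'\varphi-\tfrac t2\varphi\mathcal Y\bigr|_{g'}^2dm\geq0 .
\]

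\subsection{The region of large gradient}
On the open set $\{|dU|^2>\Lambda b\}$ we have $g'=g_q$. Put
$s_a=|dU^a|_{g_{a-1}}$ and $\omega_a=\sqrt{1+ts_a^2}$. Since $|dF^a|^2\leq b$,
we have $2Y_a(v^a)\geq s_a^2/\omega_a-b$. If $K\sigma^2\geq1$, then
\eqref{eq:SY} and \eqref{eq:phi} give
\[
S(g')\geq S(g)+t\kappa\sum_a\Bigl(\frac{s_a^2}{\omega_a}-b\Bigr).
\]
As a function of the eigenvalues of $p^Tp$, the energy $V_\varrho$ has partial
derivatives in $[0,K+C]$. Also $|dU^a|_{g'}^2\leq s_a^2/\omega_a^2$. So for
large $K$, \eqref{eq:pullback} and $g'\geq g$ give
\[
V'\leq V+\frac{19}{20}\,t\kappa\sum_a\frac{s_a^2}{\omega_a}.
\]
Finally, $\prod_a\omega_a^2=\det(g^{-1}g_q)\geq1+t\Lambda b$. If
$t\Lambda b\leq1$, then some $a$ has $s_a^2\geq\Lambda b/(2q)$, and hence
$s_a^2/\omega_a\geq\Lambda b/(3q)=20(q+n^2)b$. Altogether,
\[
S(g')-V'\geq\lambda+t\kappa n^2b\geq\lambda+t|dF'|_{g'}^4 ,
\]
which gives \eqref{eq:pointwise} on this set.

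\subsection{Expansion in the region of bounded gradient}
From now on we work at points where $|dU|^2\leq\Lambda b$. There
\begin{equation}\label{eq:bounded}
|dU|^2+|dF|^2+|\eta|^2\leq Cb .
\end{equation}
Put $H=\nabla^2U$ and $H_j=\nabla_jdU$, and define
\begin{gather*}
\mathcal X(p)=\varrho(|p|^2)\,p+\frac{\chi(p)}K\nabla W(p),\qquad
E(p)=\frac{\nabla V_\varrho(p)}K=2\varrho(|p|^2)\,p+\frac{\nabla W(p)}K,\\
\mathcal Q(H)=\sum_j\la D\mathcal X(dU)H_j,H_j\ra,\qquad
\mathcal N=|dF|^4+|H|^2+|\nu|^2+b|\eta|^2 .
\end{gather*}
We abbreviate $\mathcal X=\mathcal X(dU)$. Lower indices $i,j$ denote columns,
and an upper index $a$ denotes a row.

\emph{The scalar curvature.} Each $Y_a$ is a smooth function of $(t,dU)$ that
equals $\nabla U^a$ at $t=0$. Hence $X_a=\mathcal X^a+O(t)$ and
$\Gamma=O(t)|H|$. By the symmetry of $H$,
\[
\sum_a\tr(\nabla X_a\circ\nabla Y_a)=\mathcal Q(H)+O(t)|H|^2 .
\]
Put $\mathcal Y_1=\sum_a(\dv X_a-r\nu_a)Y_a$. Since $X_a$ is a combination of
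fields whose divergences are the $\nu_{a'}$, we have
$|\mathcal Y_1|=O(|H|+|\nu|)$; no bound on $\nabla f$ is needed.
Lemma~\ref{lem:variation} gives
\begin{multline}\label{eq:Sexp}
\frac{S(g')-S(g)}t=\mathcal Q(H)+r|\nu|^2+\sum_a\phi'(v^a)\la\mathcal X^a+r\,dU^a,\eta^a\ra\\
+\sum_a\nu_a\la dU^a,dr\ra+\dv\mathcal Y_1+O(t)(1+\mathcal N).
\end{multline}
The sum containing $dr$ is at most $2\gamma|H||\nu|\leq\gamma\mathcal N$ in
absolute value.

\emph{The energy.} Let $\Pi$ be the projection onto $T_FZ$. In a
$g'$-orthonormal frame, $dF'$ is represented by
\[
\bigl(dF+tb\,d(\Pi v)\bigr)\bigl(I-\tfrac t2\,dU^T\mathcal X\bigr)+O(t^2).
\]
Since $E(dF)$ is tangent, we obtain
\begin{equation}\label{eq:Vexp}
\frac{V'-V}t=\kappa\la E(dF),\eta\ra+\kappa\la v,B\ra-P+O(t),
\end{equation}
where
\[
B=\sum_i\II\bigl(dF_i,E(dF)_i\bigr),\qquad
P=\frac K2\la dF^TE(dF),dU^T\mathcal X\ra .
\]
As $A\geq0$, we have $P\geq Krr_0\la dF^TdF,dU^TdU\ra\geq0$.

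\emph{The normal parts.} Put $H^0_{ij}=\II(dF_i,dF_j)$ and $\nu^0=\tr H^0$. We
use a divergence to replace the normal parts of $H$ and $\nu$ by $H^0$ and
$\nu^0$. Extend $\II$ to $\R^q\times\R^q$ by means of $\Pi$, and define the
normal vectors
\[
\Theta_{ij}=\II(dU_i,\mathcal X_j),\qquad
\Upsilon=\frac1K\sum_i\II\bigl(dU_i,\nabla W(dU)_i\bigr).
\]
Let $\beta\in[0,1]$ be a fixed smooth function of $|dU|$, equal to $1$ for
$|dU|\leq2L$ and to $0$ for $|dU|\geq3L$. If $L=0$, put $\beta=0$. With $e_a$
the standard basis of $\R^q$, set
\[
\theta_a=\sum_j\la\beta\,\II(e_a,\mathcal X_j),\eta_j\ra,\qquad
\mathcal Y_2=\sum_a(2\theta_a-\beta\Upsilon^a)Y_a,\qquad
\mathcal Y=\mathcal Y_1+\mathcal Y_2 .
\]
The fields $\beta\,\II(e_a,\mathcal X)$ and $\beta\Upsilon$ are bounded by
$C_L$, and their covariant derivatives by $C_L(1+|\eta|+|H|)$. The normal part
of $\nabla\eta$ is $H-H^0$. Since $\Upsilon$ is normal,
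$\sum_i\la\partial_i(\beta\Upsilon),dF_i\ra=-\beta\la\Upsilon,\nu^0\ra$. Using
$\dv Y_a=\nu_a$, we conclude that
\begin{equation}\label{eq:Y2}
\dv\mathcal Y_2=\beta\mathcal T+\mathcal E+O(t)(1+\mathcal N),\qquad
\mathcal T=2\la\Theta,H-H^0\ra-\la\Upsilon,\nu-\nu^0\ra,
\end{equation}
where $|\mathcal E|\leq C_L|\eta|(1+|\eta|+|H|+|\nu|)$, and $\mathcal E=0$ if
$L=0$.

For $L\geq1$, call a term \emph{negligible} if it is bounded by
$C_Lb^{-1/2}(1+\mathcal N)$. Any term bounded in the same way as $\mathcal E$
is negligible. Combining \eqref{eq:phi} and \eqref{eq:Sexp}--\eqref{eq:Y2}, we
find
\begin{equation}\label{eq:total}
\frac{S(g')-V'-\lambda}t-\dv\mathcal Y-\frac t4|\mathcal Y|_{g'}^2
\geq\mathcal G-\gamma\mathcal N-\mathcal E-O(t)(1+\mathcal N),
\end{equation}
where
\[
\mathcal G=\mathcal Q(H)+r|\nu|^2-\kappa\la v,B\ra
+\kappa\la\mathcal X+r\,dU-E(dF),\eta\ra+P-\beta\mathcal T+\mathcal D .
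\]
The term $\mathcal D$ comes from $\phi'-\kappa$ and satisfies
$|\mathcal D|\leq C|dU||\eta||\nu|^2/(\kappa\sigma^2)$.

\subsection{Positivity of the leading term}

\begin{lemma}\label{lem:positive}
For suitable $\sigma$, $K$ and $\gamma$, we have $\mathcal G\geq4\gamma\mathcal N$
up to a negligible term, which is absent if $L=0$.
\end{lemma}

\begin{proof}
Since $\varrho$ is nondecreasing,
\begin{equation}\label{eq:monotone}
2\la r\,dU-r_0\,dF,\eta\ra=(r+r_0)|\eta|^2+(r-r_0)(|dU|^2-|dF|^2)\geq(r+r_0)|\eta|^2 .
\end{equation}

\emph{Case 1: $|dU|\geq2L$.} This is the only case if $L=0$. Here $r=1$ and
$|D\mathcal X-I|\leq C/K$. By \eqref{eq:bounded},
$|\mathcal D|\leq C|\nu|^2/(K\sigma^2)$. We also have
\[
|\chi(dU)\nabla W(dU)-\nabla W(dF)|\leq C|\eta|,
\]
because $D^2W$ is bounded and $|dU|\geq2|dF|$ wherever $\chi(dU)\neq1$.
Moreover, $|B|\leq C|dF|^2$ and $|\Theta|+|\Upsilon|\leq C|dU|^2$. For large
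$K$, \eqref{eq:monotone} and $\kappa|v|\leq|\nu|$ therefore give
\[
\mathcal G\geq\tfrac12\bigl(|H|^2+|\nu|^2+Kb|\eta|^2\bigr)+P-C\bigl(|dF|^4+|dU|^4\bigr).
\]
If $|\eta|\leq|dU|/(10n)$, then $r_0=1$ and $P\geq K|dU|^4/(2n)$. Otherwise
$|dF|^4+|dU|^4\leq Cb|\eta|^2$ by \eqref{eq:bounded}. In both situations
$\mathcal G\geq\frac12\mathcal N$ if $K$ is large.

\smallskip
In the remaining cases $|dU|<2L$. Then $\beta=1$, $\chi=1$ near $dU$, and
$\mathcal D$ is negligible. The convexity of $W$ and \eqref{eq:monotone} give
\begin{equation}\label{eq:convex}
\mathcal Q\geq r|\cdot|^2,\qquad
\kappa\la\mathcal X+r\,dU-E(dF),\eta\ra\geq\kappa r_0|\eta|^2\geq\delta b|\eta|^2 .
\end{equation}

\emph{Case 2: $|dU|<2L\leq|\eta|$.} Now $|dF|\leq2|\eta|$, and $\mathcal T$ is
negligible. Since $r_0\geq\delta/K$, we have $|B|\leq Cr_0|dF|^2$. So for small
$\sigma$, chosen independently of $K$,
\[
\kappa|\la v,B\ra|\leq C\sigma\kappa r_0|\eta|^2\leq\tfrac12\kappa r_0|\eta|^2 .
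\]
Up to a negligible term, it follows that
$\mathcal G\geq\frac\delta K(|H|^2+|\nu|^2)+\frac\delta2b|\eta|^2$. This
suffices, because $|dF|^4\leq4nb|\eta|^2$.

\emph{Case 3: $|dU|<2L$ and $|\eta|<2L$.} Write $\approx$ for equality up to a
negligible term. By Lemma~\ref{lem:W}(2) and $\la dF,H^0_i\ra=0$, the matrix
$D\mathcal X(dU)H^0_i$ differs from $(\Theta_{ij})_j$ by at most $C_L|\eta|$.
Likewise $|B-2r\nu^0-\Upsilon|\leq C_L|\eta|$, and \eqref{eq:phi} gives
$\kappa\la v,B\ra\approx\la\nu,B\ra$. Expanding about $(H^0,\nu^0)$, we obtain
\begin{align*}
\mathcal Q(H)&\approx\mathcal Q(H-H^0)+2\la\Theta,H-H^0\ra+\la\Theta,H^0\ra,\\
r|\nu|^2-\kappa\la v,B\ra&\approx r|\nu-\nu^0|^2-\la\Upsilon,\nu-\nu^0\ra-\la\tr\Theta,\nu^0\ra .
\end{align*}
The two middle terms add up to $\mathcal T$ and so cancel in $\mathcal G$. Put
$p=dF$, $J=A(p)p$ and $s=Kr_0\geq\delta$. By the Gauss equation
\eqref{eq:gauss},
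\[
\la\Theta,H^0\ra-\la\tr\Theta,\nu^0\ra\approx-\frac1K\bigl(s\,\mathcal R_p(p)+2\,\mathcal R_p(J)\bigr).
\]
On the other hand,
\[
P\approx\frac1K\bigl(s^2|p^Tp|^2+3s\la p^Tp,p^TJ\ra+2|p^TJ|^2\bigr).
\]
Lemma~\ref{lem:W}(3) and \eqref{eq:convex} now give, up to a negligible term,
\[
\mathcal G\geq\frac\delta K\bigl(|H-H^0|^2+|\nu-\nu^0|^2\bigr)+\delta b|\eta|^2+\frac{\delta^2}{nK}|dF|^4 .
\]
Since $|H^0|+|\nu^0|\leq C|dF|^2$, the lemma follows for a small $\gamma$ that
does not depend on $L$ or $b$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:step}]
If $L\geq1$, choose $b_0$ so that the negligible terms in \eqref{eq:total} and
Lemma~\ref{lem:positive} add up to at most $\gamma\mathcal N+\epsilon/2$. Note
that $|dF'|_{g'}^4=|dF|^4+O(t)$. Choose $t_0$ so that all the $O(t)$ terms add
up to at most $\gamma\mathcal N+\epsilon/2$. What remains of
$4\gamma\mathcal N$ is $\gamma\mathcal N\geq\gamma|dF|^4$. This proves
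\eqref{eq:pointwise} in the region of bounded gradient.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
Choose $\delta$ so that $W(dF)+\delta|dF|^2\leq V_*(dF)+\varepsilon/3$ on $M$.
This fixes $K$ and $\gamma$. Since $\int^\infty dx/(1+x)$ diverges, there is a
profile $\varrho_0$, of some width $L\geq1$, that equals $\delta/K$ on
$[0,\max|dF|^2]$. Then
\[
\lambda\bigl(g,V_{\varrho_0}(dF)\bigr)\geq\lambda\bigl(g,V_*(dF)\bigr)-\varepsilon/3 .
\]

We first raise the profile to $1$. Given $t_*>0$ and an integer $j_*\geq1$, put
$t=t_*/j_*$. For $0\leq j\leq j_*$, the function
$\varrho_j=(1-j/j_*)\varrho_0+j/j_*$ is a profile of width $L$, and
\[
V_{\varrho_{j+1}}(p)-V_{\varrho_j}(p)\leq\frac{tK}{t_*}|p|^2
\leq t\gamma|p|^4+\frac{tK^2}{4\gamma t_*^2}.
\]
Choose $t_*$ and then $\epsilon$ so that
$K^2/(4\gamma t_*)+t_*\epsilon\leq\varepsilon/3$. Fix
$b>\max\{b_0,\varepsilon^2\}$ with $F^*g_Z\leq bg$, and take $j_*$ so large that
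$t\leq t_0$ for $I=\{b\}$. Apply Proposition~\ref{prop:step} successively with
$\varrho_0,\dots,\varrho_{j_*-1}$; this is allowed by \eqref{eq:lip}. We reach
the profile $\varrho\equiv1$, and the eigenvalue drops by at most
$\varepsilon/3$.

We then lower $b$. Apply the proposition repeatedly with $L=0$,
$I=[\varepsilon^2,b]$, a new $\epsilon$ and a fixed $t\leq\min\{t_0,1\}$. After
each step, replace $b$ by $(1-tb/4)b$. Each step increases $1/b$ by at least
$t/4$. Hence $b\leq\varepsilon^2$ after at most $1+4/(t\varepsilon^2)$ steps,
and the map is then $\varepsilon$-Lipschitz. The eigenvalue drops by at most
$(1+4\varepsilon^{-2})\epsilon$, which is at most $\varepsilon/3$ for small
$\epsilon$. Since $V_\varrho\geq0$, the final metric satisfies
$\lambda(g',0)\geq\lambda(g,V_*(dF))-\varepsilon$.
\end{proof}

\end{document}
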